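\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}^4}
\newcommand{\e}{\epsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eop}{\hfill $\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{The differential equation $Pu+2Q=2\kappa e^{4u}$ on a compact
four-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(M,g)$ be a compact Riemannian four-manifold with Paneitz operator $P$
and total $Q$-curvature $\kappa$. By a theorem of Djadli and Malchiodi, $g$ is
conformal to a metric of constant $Q$-curvature if $\ker P=\R$ and $\kappa$ is
not a positive integer multiple of $8\pi^2$. We show that neither hypothesis
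can be removed. In particular, for every integer $m\geq1$ there is a conformal
class with $P\geq0$, $\ker P=\R$ and $\kappa=8\pi^2m$ which contains no metric
of constant $Q$-curvature.
\end{abstract}

\section{Introduction and main result}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension four,
without boundary. Write $\Delta=\dv\nabla$ and $T=\frac23Rg-2\Ric$. The
$Q$-curvature and the Paneitz operator of $g$ are
$$
Q=\frac1{12}\left(-\Delta R+R^2-3|\Ric|^2\right),\qquad
Pu=\Delta^2u-\dv(T\nabla u).
$$
For the metric $e^{2u}g$ they become $e^{-4u}(Q+\frac12Pu)$ and $e^{-4u}P$, so
that $\kappa=\int_MQ$ is a conformal invariant. The uniformization problem for
$Q$-curvature asks whether $g$ is conformal to a metric with constant $Q$, that
is, whether one can solve
\begin{equation}\label{main}
Pu+2Q=2\kappa e^{4u},\qquad \int_Me^{4u}=1.
\end{equation}

Chang and Yang ([CY]) solved (\ref{main}) when $P\geq0$, $\ker P=\R$ and
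$\kappa<8\pi^2$. Djadli and Malchiodi ([DM]) solved it whenever
\begin{equation}\label{dm}
\ker P=\R\qquad\mbox{and}\qquad \kappa\neq8\pi^2m\quad(m=1,2,\dots).
\end{equation}
At the excluded values of $\kappa$, sequences of solutions may concentrate at
points ([DR], [M]).

The same difficulty occurs on a Riemann surface of area one for the equation
$\Delta u=8\pi-8\pi he^u$ of Kazdan and Warner ([KW]). Ding, Jost, Li and Wang
([DJLW]) overcame it by assuming an inequality for the expansions of $h$ and of
the Green function at a possible concentration point. Li, Li and Liu ([LLL])
carried that method over to (\ref{main}) with $\kappa=8\pi^2$. For
$\kappa=8\pi^2m$, Ndiaye ([N1]) and Ahmedou-Ndiaye ([AN]) obtained solutions
under related sign or index conditions. The corresponding condition in the
Yamabe problem always holds, by the positive mass theorem. As (\ref{main})
contains no freely prescribed function, one might hope that no condition is
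needed here either. Our main result says that this is false at every excluded
value.

\begin{theorem}\label{t1}
For every integer $m\geq1$ there is a compact Riemannian four-manifold $(M,g)$
with
$$
P\geq0,\qquad \ker P=\R,\qquad \int_MQ=8\pi^2m,
$$
such that no metric conformal to $g$ has constant $Q$-curvature.
\end{theorem}

\begin{remark}
For $m=1$, the functional
$$
J(u)=\int_MuPu+4\int_MQu-8\pi^2\log\int_Me^{4u}
$$
of this metric is bounded from below by the Adams inequality $($see
{\rm[CY]}$)$, and it has no critical point. Thus the strict inequality in the
theorem of Chang and Yang is necessary.
\end{remark}

The proof has three steps. First we find an almost hyperbolic manifold on which
$P$ is positive modulo constants and the Green function of $P$ is close to that
of hyperbolic space $\Hy$. On this manifold a concentrating solution needs
slightly more than $8\pi^2$ of curvature for each bubble.

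Next we subtract from $Q$ a nonnegative function which brings the total down to
$8\pi^2m$ and has a sharp peak around a point $p$. A solution of the modified
equation must have less than $8\pi^2$ of curvature near $p$, and the rest must
form bubbles. We show that the deficit at $p$ and the excess of the bubbles
cannot cancel.

Finally we realize the subtraction geometrically. A rapid oscillation of the
metric, small in $C^1$ but not in $C^2$, lowers $Q$ in the weak sense by a
prescribed amount and hardly changes the Green function.

The last step also shows that the first hypothesis in (\ref{dm}) is needed,
whatever the value of $\kappa$.

\begin{theorem}\label{t2}
For every real number $\kappa$ there is a compact Riemannian four-manifold
$(M,g)$ with $\int_MQ=\kappa$ such that no metric conformal to $g$ has constant
$Q$-curvature.
\end{theorem}

The obstruction behind Theorem \ref{t2} comes from $\ker P$ and was studied by
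Gover ([G]). That $P$ can have a nontrivial kernel on a product of surfaces was
observed by Eastwood and Singer ([ES]). We know of no earlier example of a
compact four-manifold on which (\ref{main}) has no solution.

Several of our tools have precedents. Section 2 depends on a spectral theorem
of Bergeron and Clozel ([BC]), which in turn rests on Arthur's work on
automorphic forms. Section 3 uses an identity of Kazdan-Warner type and the
estimate of Brezis and Merle ([BM]). The excess curvature of a bubble was
computed by Chen and Lin ([CL]) on surfaces and by Ndiaye ([N2]) in dimension
four. We need estimates that survive the oscillation of the metric, and we
prove them directly. The oscillations are modelled on the high frequency limit
in general relativity ([B]).

Throughout, $d$ is the distance, $|M|$ the volume, $\|\cdot\|$ the $L^2$ norm,
and $L^s_n$ the Sobolev space of functions with $n$ derivatives in $L^s$. The
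letters $c$, $C$ denote positive constants.

\section{The Green function on an almost hyperbolic manifold}

In this section we construct the background metric. The integer $m\geq1$ is
fixed. When $\ker P=\R$, we define the symmetric kernel $K$ by
$$
PK(\cdot,y)=64\pi^2\Big(\delta_y-\frac1{|M|}\Big),\qquad\int_MK(\cdot,y)=0,
$$
and write $K*\mu=\int K(\cdot,y)\,d\mu(y)$. Within the injectivity radius we
set $H=K+8\log d$. Given distinct points $p,a_1,\dots,a_n$ with $1\leq n\leq
m$, we put, for $x$ near $a_i$,
$$
W_i(x)=H(x,a_i)+\sum_{l\neq i}K(x,a_l)+(m-n+1)K(x,p).
$$

\begin{proposition}\label{base}
There are a compact Riemannian four-manifold $(M,g)$ and a number $\eta>0$ with
the following properties.

$(i)$ $P\geq0$, $\ker P=\R$ and $Q>8\pi^2(m+1)/|M|$. The sectional curvature
lies in $[-\frac32,0]$, and the injectivity radius exceeds $10$.

$(ii)$ If $p,a_1,\dots,a_n$ are as above and $|\nabla W_i(a_i)|\leq\eta$ for
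all $i$, then these $n+1$ points have mutual distances at least $1$, and
$\nabla^2W_i(a_i)\geq3g$ for all $i$.
\end{proposition}

We begin with the regularity of $H$ for an arbitrary smooth metric.

\begin{lemma}\label{reg}
Let $r=d(\cdot,y)$. Within the injectivity radius,
$$
P\log r=-8\pi^2\delta_y+O(r^{-1}).
$$
If $\ker P=\R$, then $H$ is of class $C^2$, and $K\geq-C$,
$|\nabla_xK|\leq Cd^{-1}$, $|\nabla_x^2K|\leq Cd^{-2}$.
\end{lemma}

Proof:
In normal coordinates at $y$ the volume density is
$1-\frac16\Ric(x,x)+O(r^3)$. Hence
$$
\Delta\log r=\frac2{r^2}-\frac{\Ric(x,x)}{3r^2}+\frac{O(r^3)}{r^2},
$$
where $O(r^3)$ is a smooth function. Applying $\Delta$ again gives
$$
\Delta^2\log r=-8\pi^2\delta_y+\frac{4\Ric(x,x)}{r^4}-\frac{2R}{3r^2}+O(r^{-1}).
$$
On the other hand,
$$
\dv(T\nabla\log r)=\frac{{\rm tr}\,T}{r^2}-\frac{2T(x,x)}{r^4}+O(r^{-1})
=\frac{4\Ric(x,x)}{r^4}-\frac{2R}{3r^2}+O(r^{-1}).
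$$
The first assertion follows, with a constant controlled by finitely many
derivatives of the metric.

So $PH(\cdot,y)=O(r^{-1})$, and $H(\cdot,y)$ is locally bounded in
$L^3_4\subset C^{2,2/3}$, uniformly in $y$. By symmetry
$H(\cdot,y)-H(\cdot,y')=O(d(y,y'))$. Interpolation shows that $\nabla^2_xH$ is
H\"older continuous in $(x,y)$, and so is $\nabla_y^2H$. Schauder theory for
$\Delta_x+\Delta_y$ gives $H\in C^2$. The bounds for $K$ follow.
\eop

Consider the quadratic form $x_1^2+x_2^2+x_3^2+x_4^2-\sqrt2\,x_5^2$ over
$\mathbb{Z}[\sqrt2]$. Its special orthogonal group acts properly and
cocompactly on $\Hy$. The principal congruence subgroups of level $2^n$ are
normal, decreasing, and have trivial intersection. For large $n$ they therefore
define compact hyperbolic manifolds $(M,g_0)$, whose injectivity radii are at
least $1$ and tend to infinity. Let $\mathcal F$ be this family. We quote the
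theorem of Bergeron and Clozel ([BC]) on the spectrum of congruence hyperbolic
manifolds, in dimension four.

\begin{lemma}\label{bc}
On every manifold in $\mathcal F$, the spectrum of $-\Delta$ on functions is
contained in
$$
\{0,2\}\cup\Big[\frac94-\Big(\frac12-\frac1{17}\Big)^2,\infty\Big).
$$
\end{lemma}

Of the left endpoint of the interval we use only that it exceeds $2$. A
hyperbolic metric has $Q=3$ and $P=(-\Delta)(-\Delta-2)$. Thus $P\geq0$ on
these manifolds, but the eigenvalue $2$ may contribute to its kernel. The next
lemma removes this contribution, uniformly over $\mathcal F$.

\begin{lemma}\label{lift}
For every $j\geq2$ there is $\delta_j\in(0,1)$ such that each
$(M,g_0)\in\mathcal F$ carries a metric $g$ with $\|g-g_0\|_{C^j}\leq1/j$ and
$$
\int_MuP_gu\geq\delta_j\|u\|^2\quad\mbox{whenever}\quad\int_Mu=0.
$$
\end{lemma}

Proof:
All constants in this proof are independent of $M$. For $u$ of mean zero write
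$u=\psi+v$, where $-\Delta_{g_0}\psi=2\psi$ and $v$ is orthogonal to this
eigenspace. Let $q_0$ be the quadratic form of $P_{g_0}$. Lemma \ref{bc} and
elliptic estimates give
$$
q_0(u)=q_0(v)\geq c\|v\|_{L^2_2}^2,\qquad \|\psi\|_{L^2_n}\leq C_n\|\psi\|.
$$

Take a maximal $2r$-separated set $\{y_\alpha\}$. The balls $B(y_\alpha,r)$ are
disjoint, and the balls $B(y_\alpha,2r)$ cover $M$ with bounded multiplicity.
By the Poincar\'e inequality,
$$
\int_{B(y_\alpha,2r)}|\nabla\psi|^2\leq C\int_{B(y_\alpha,r/2)}|\nabla\psi|^2
+Cr^2\int_{B(y_\alpha,2r)}|\nabla^2\psi|^2 .
$$
Since $\|\nabla\psi\|^2=2\|\psi\|^2$, we can fix $r$ so small that
\begin{equation}\label{obs}
\sum_\alpha\int_{B(y_\alpha,r/2)}|\nabla\psi|^2\geq c\|\psi\|^2.
\end{equation}

On $B(y_\alpha,r)$ use the coordinates of the ball model, so that
$g_0=\Omega^2|dx|^2$. Let $\zeta$ be a fixed cutoff function supported in this
ball and equal to $1$ on $B(y_\alpha,r/2)$. On each ball replace $g_0$ by
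$g=\Omega^2\bar g$, where
$$
\bar g=dx_1^2+\sum_{l=2}^4e^{2tw_l}dx_l^2,\qquad
w_l=\zeta\cos\Big(kx_1+\frac{2\pi l}3\Big).
$$
Here $k$ is large and $0<t\leq1$. As $\sum w_l=0$, the volume form does not
change. By conformal covariance, the quadratic form $q$ of $P_g$ is
$$
q(u)=q_0(u)+\sum_\alpha\int\Big((\bar\Delta u)^2-\Big(\sum_i\partial_i^2u\Big)^2
+\bar T^{il}\partial_iu\,\partial_lu\Big)dx.
$$
Expanding in $t$, we get $q=q_0+tq_1+t^2q_2+t^3q_3$, where $q_1$, $q_2$ and the
remainder $q_3$ have norm $O(k^2)$ as forms on $L^2_2$.

The coefficients of
$\bar\Delta=\partial_1^2+\sum_{l\geq2}\partial_le^{-2tw_l}\partial_l$ and their
$t$-derivatives are bounded independently of $k$. In $\bar T$, the terms of
order $k^2$ are those in which no derivative falls on $\zeta$. They can be read
off from the case of constant $\zeta$. There $\bar g$ is a multiply warped
product, its Ricci tensor is diagonal, and
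$$
\overline{\Ric}{}^{11}=\bar R=-t^2\sum_l(\partial_1w_l)^2
=-\tfrac32t^2k^2\zeta^2,\qquad
\overline{\Ric}{}^{ll}=tk^2w_le^{-2tw_l}\quad(l\geq2).
$$
Hence $\bar T=tT_1+t^2T_2+\cdots$, where, up to terms $O(k)$, the tensors $T_1$
and $T_2$ are diagonal with
$$
T_1^{11}=0,\quad T_1^{ll}=-2k^2w_l,\qquad
T_2^{11}=2k^2\zeta^2,\quad T_2^{ll}=k^2(4w_l^2-\zeta^2).
$$

We draw three conclusions. First,
$4w_l^2-\zeta^2=\zeta^2(1+2\cos(2kx_1+4\pi l/3))$. One integration by parts in
$x_1$ and (\ref{obs}) give, for large $k$,
$$
q_2(\psi)\geq ck^2\|\psi\|^2.
$$
Second, every coefficient of $q_1$ is a sum of terms $k^ne^{\pm ikx_1}$, with
$n\leq2$, times fixed smooth functions of compact support. Repeated integration
by parts gives
$$
|q_1(\psi)|\leq C_jk^{-j-1}\|\psi\|^2.
$$
Third, the bilinear form satisfies
$$
|q_1(\psi,v)|\leq C\|\psi\|\,\|v\|_{L^2_2}.
$$
For the terms with $n=1$ this needs one integration by parts in $x_1$. The
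terms with $n=2$ are multiples of $k^2\int w_l\partial_l\psi\,\partial_lv$ with
$l\geq2$. In these we first move $\partial_l$ off $v$, which costs no power of
$k$, and then integrate by parts twice in $x_1$.

Now take $t=k^{-j-1}$. Then $\|g-g_0\|_{C^j}\leq C_j/k$ and $tk^2\leq1/k$, so
$$
q(u)\geq\Big(c-\frac Ck\Big)\|v\|^2_{L^2_2}-Ct\|\psi\|\,\|v\|_{L^2_2}
+(ck^2-C_j)t^2\|\psi\|^2.
$$
For $k$ large, depending only on $j$, the right side is at least $t^2\|u\|^2$.
\eop

Choose $M_j\in\mathcal F$ with injectivity radius $R_j\geq j/\delta_j$, and
give it the metric of Lemma \ref{lift}. Uniformly on $M_j$, the sectional
curvature tends to $-1$ and $Q$ tends to $3$. The volume and the injectivity
radius of the new metric tend to infinity.

On $\Hy$ we have $-\Delta\geq\frac94$, so $P\geq\frac9{16}$ and $P$ is
invertible on $L^2$. The $L^2$ solution of $Pu=64\pi^2\delta_y$ is
$K_0(d(\cdot,y))$, where
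$$
K_0(d)=-8\log\tanh\frac d2-4+4\tanh^2\frac d2 .
$$
Indeed, in the ball model with $y=0$ this is Boggio's function
$-8\log|x|-4+4|x|^2$. Its Euclidean bilaplacian is $64\pi^2\delta_0$, and it is
$O(e^{-2d})$ at infinity. We note that
\begin{equation}\label{model}
K_0'<0,\qquad H_0(d):=K_0(d)+8\log d=H_0(0)+\tfrac53d^2+O(d^4),
\end{equation}
and that $H_0$ is a smooth function of $d^2$.

\begin{lemma}\label{conv}
Let $x_j,y_j\in M_j$. If $d(x_j,y_j)$ is bounded, the gradient and the Hessian
of $H(\cdot,y_j)-H_0(d(\cdot,y_j))$ at $x_j$ tend to zero. If
$d(x_j,y_j)\to\infty$, those of $K(\cdot,y_j)$ at $x_j$ tend to zero.
\end{lemma}

Proof:
We first show that $\|K(\cdot,y)\|$ is bounded independently of $y$ and of
large $j$. If $\phi_i$ are orthonormal eigenfunctions of $P$ with eigenvalues
$\lambda_i$, then
$$
\|K(\cdot,y)\|^2=(64\pi^2)^2\sum_{\lambda_i>0}\lambda_i^{-2}\phi_i(y)^2 .
$$
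The sum over $\lambda_i>\frac14$ is bounded because of the local estimate
\begin{equation}\label{loc}
|u(y)|\leq C\big(\|Pu\|_{L^2(B(y,1))}+\|u\|_{L^2(B(y,1))}\big).
\end{equation}
Let $\mathcal L$ be the span of the $\phi_i$ with $\lambda_i\leq\frac14$. Let
$\chi$ be a cutoff function supported in the hyperbolic ball $B(y,R_j/2)$,
equal to $1$ on $B(y,R_j/4)$, with derivatives $O(1/R_j)$. This ball embeds in
$\Hy$, where the form of $P$ is at least $\frac9{16}$ and controls the $L^2_2$
norm. So, for large $j$, the perturbed operator satisfies $P\geq\frac12$ on
functions supported in the ball. For $u\in\mathcal L$ we obtain
$$
\|\chi u\|\leq2\|P(\chi u)\|\leq2\|\chi Pu\|+CR_j^{-1}\|u\|.
$$
Now $Pu\in\mathcal L$ and $\|Pu\|\leq\frac14\|u\|$. Thus
$A=\sup_{\mathcal L}\|\chi u\|/\|u\|$ satisfies $A\leq\frac12A+C/R_j$. By
(\ref{loc}), $|u(y)|\leq C\|u\|/R_j$ on $\mathcal L$, which means that
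$\sum_{\lambda_i\leq1/4}\phi_i(y)^2\leq CR_j^{-2}$. The positive eigenvalues
are at least $\delta_j\geq1/R_j$, so the bound follows.

Identify larger and larger balls around $x_j$ with balls in $\Hy$. The metrics
converge smoothly on compact sets. Along a subsequence, $K(\cdot,y_j)$ converges
weakly on compact sets to some $u\in L^2(\Hy)$. If $y_j\to y$, then
$Pu=64\pi^2\delta_y$, so $u=K_0(d(\cdot,y))$. If $d(x_j,y_j)\to\infty$, then
$Pu=0$, so $u=0$. In the first case $H(\cdot,y_j)$ is locally bounded in
$C^{2,2/3}$ by the proof of Lemma \ref{reg}. In the second case the same is
true of $K(\cdot,y_j)$. The convergence is therefore locally in $C^2$.
\eop

{\it Proof of Proposition \ref{base}}:
We claim that $M_j$ with $\eta=1/j$ will do for large $j$. Part $(i)$ is clear.
Suppose that $(ii)$ fails along a subsequence. We may assume that $n$ is fixed
and that each mutual distance among $p,a_1,\dots,a_n$ either stays bounded or
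tends to infinity. This divides the points into clusters.

Suppose that a cluster has more than one point. Choose in it two points $a$,
$b$ at maximal distance. One of them is not $p$, say $a=a_i$. Let $e$ be the
gradient of $d(\cdot,b)$ at $a$. For any other point $y$ of the cluster,
$d(\cdot,b)$ is convex along the segment from $a$ to $y$, and
$d(y,b)\leq d(a,b)$. Hence $\langle\nabla d(\cdot,y),e\rangle\geq0$ at $a$.
Lemma \ref{conv} and (\ref{model}) now give
$$
\langle\nabla W_i(a_i),e\rangle\leq K_0'(d(a,b))+o(1)\leq-c,
$$
contrary to $|\nabla W_i(a_i)|\leq1/j$.

So all mutual distances tend to infinity. The same lemma then gives
$\nabla^2W_i(a_i)=\frac{10}3g+o(1)$, and $(ii)$ holds after all.
\eop

\section{The limit equation}

We fix $(M,g)$ and $\eta$ as in Proposition \ref{base}, and a point $p\in M$.
In this section we lower $Q$ in such a way that (\ref{main}) cannot be solved,
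even approximately.

Let $1\leq n\leq m$. A configuration of distinct points $a_1,\dots,a_n$ of
$M\setminus\{p\}$ is called {\it balanced} for a function $V$ if
$\nabla(W_i+V)(a_i)=0$ for all $i$.

\begin{lemma}\label{choice}
There are a function $f\geq0$, with $\sqrt f$ smooth and
$\int_M(Q/8\pi^2-f)=m+1$, and a compact neighbourhood $U$ of $p$, disjoint from
$\supp f$, with the following property. If $a_1,\dots,a_n$ is balanced for
$$
V_0=K*(f-Q/8\pi^2),
$$
then each $a_i$ is an interior point of $U$, and
$\nabla^2(W_i+V_0)(a_i)\geq\frac52g$.
\end{lemma}

Proof:
Let $\mathcal C_n$ be the compact set of configurations for which
$p,a_1,\dots,a_n$ have mutual distances at least $\frac12$. Choose a finite
dimensional space of smooth functions $v$ such that
$v\mapsto(\nabla v(a_i))_i$ is onto for each configuration in each
$\mathcal C_n$. The vector field $Z_v=(\nabla(W_i+v)(a_i))_i$ is of class $C^1$
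by Lemma \ref{reg}. By Sard's theorem, for almost every $v$ its zeros in the
interior of $\mathcal C_n$ are nondegenerate. Take such a $v$, so small that
$|\nabla v|<\eta/2$, $|\nabla^2v|<\frac14$ and
$$
f_0=\frac Q{8\pi^2}-\frac{m+1}{|M|}+\frac{Pv}{64\pi^2}>0 .
$$
Then $K*(f_0-Q/8\pi^2)$ equals $v$ up to a constant. By Proposition
\ref{base}$(ii)$, the configurations balanced for $v$ have mutual distances at
least $1$, so they are finite in number. Let $S$ consist of $p$ and all their
points.

For small $r$ let $\chi$ be a smooth function with $0\leq\chi\leq1$, equal to
$0$ within distance $r$ of $S$ and to $1$ beyond distance $2r$. Put
$f=c_r\chi^2f_0$, where $c_r=1+O(r^4)$ is chosen to make $\int f=\int f_0$. By
Lemma \ref{reg},
$$
|\nabla(V_0-v)|\leq Cr^3,\qquad|\nabla^2(V_0-v)|\leq Cr^2 .
$$
Proposition \ref{base}$(ii)$ thus applies to every configuration balanced for
$V_0$, and it gives the Hessian bound. Such a configuration also has mutual
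distances at least $1$ and satisfies $|Z_v|\leq Cr^3$. By nondegeneracy it lies
within $Cr^3$ of a zero of $Z_v$. For small $r$ we can take $U$ to be the
closed $r/2$-neighbourhood of $S$.
\eop

Fix a radial function $b\geq0$ on $\R^4$ of integral one, supported in
$1\leq|\xi|\leq2$, with $\sqrt b$ smooth. For small $\e>0$ define
$b_\e(\exp_p\e\xi)=c_\e\e^{-4}b(\xi)$, where $c_\e\to1$ is chosen to make
$\int_Mb_\e=1$. Put
$$
V_\e=V_0+K*b_\e,\qquad U_\e=U\setminus\{\e/2<d(\cdot,p)<3\e\}.
$$
The function $Q-8\pi^2(f+b_\e)$ has integral $8\pi^2m$. If it replaces $Q$ in
(\ref{main}), then $\rho=me^{4u}$ is a constant multiple of
$\exp(K*\rho+V_\e)$. We allow an error in this relation.

Let $\rho$ be a smooth positive function of integral $m$, and let $\mu$ be the
measure with density $\rho$. We call $\rho$ an {\it $(\e,\theta)$-solution} if
\begin{equation}\label{approx}
\rho=\gamma\exp(K*\mu+V_\e+\omega)
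\end{equation}
for a constant $\gamma>0$ and a smooth function $\omega$ such that
\begin{equation}\label{err}
\|\omega\|_{C^0(M)}+\|\omega\|_{C^2(U_\e)}\leq\theta,\qquad
\Big|\int X\omega\,d\mu\Big|\leq\theta\|X\|_{C^1}\,\mu(\supp X)
\end{equation}
for all smooth vector fields $X$.

\begin{proposition}\label{none}
If $\e$ and $\theta$ are sufficiently small, there is no
$(\e,\theta)$-solution.
\end{proposition}

For the rest of this section we assume that there is a sequence of
$(\e,\theta)$-solutions with $\e\to0$ and $\theta\to0$. We omit the index and
pass to subsequences freely.

Write $X_x$ and $X_y$ for the action of a vector field $X$ on the two variables
of a kernel. From $\int\dv(\rho X)=0$ and the symmetry of $K$ we get
\begin{equation}\label{kw}
\int(\dv X+XV_\e+X\omega)\,d\mu+\frac12\iint(X_x+X_y)K\,d\mu\,d\mu=0 .
\end{equation}
By the first variation formula, $D_X(x,y)=(X_x+X_y)\log d(x,y)$ is the mean of
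$\langle\nabla_eX,e\rangle$ over the segment from $x$ to $y$, where $e$ is the
unit tangent. In particular $|(X_x+X_y)K|\leq C\|X\|_{C^1}$.

When a centre $z$ has been chosen, we write $|x|=d(x,z)$ and
$Y=\frac12\nabla|x|^2$. On $B(z,2)$ the function $|x|^2$ is convex, and Hessian
comparison gives $g\leq\nabla Y\leq(1+\frac12|x|^2)g$. Therefore
\begin{equation}\label{comp}
4\leq\dv Y\leq4+2|x|^2,\qquad 1\leq D_Y(x,y)\leq1+\tfrac14(|x|^2+|y|^2).
\end{equation}

\begin{lemma}\label{quant}
Let $r\leq1$, and let $B(z,2r)$ lie in a fixed compact subset of
$M\setminus\{p\}$. Then $s=\mu(B(z,r/2))$ satisfies
$$
|s(1-s)|\leq\frac Cr\int_{B(z,2r)}|x|\,d\mu+C\theta .
$$
\end{lemma}

Proof:
Let $N=r^{-1}\int_{B(z,2r)}|x|\,d\mu$. The annulus $r/2\leq|x|<2r$ has measure
at most $2N$. Use (\ref{kw}) with $X=\chi Y$, where $\chi$ is a cutoff function
supported in $B(z,2r)$, equal to $1$ on $B(z,r)$, and $|\nabla\chi|\leq C/r$.
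Then $\|X\|_{C^1}\leq C$, and the first integral is $4s+O(N+\theta)$.

The kernel $(X_x+X_y)K$ is bounded. It is $-8+O(|x|+|y|)$ if $|x|,|y|<r/2$. It
is $O(|x|/r)$ if $|x|<r/2$ and $|y|\geq2r$. It vanishes if $|x|,|y|\geq2r$. So
the second term of (\ref{kw}) is $-4s^2+O(N)$.
\eop

\begin{lemma}\label{limit}
We have $\gamma\leq C\e^4$, and $\mu$ converges weakly to
$$
(m-n)\delta_p+\delta_{a_1}+\dots+\delta_{a_n},
$$
where either $n=0$ or $a_1,\dots,a_n$ is balanced for $V_0$. On compact sets
avoiding $p$ and the $a_i$ we have $\rho\leq C\gamma$.
\end{lemma}

Proof:
On $B(p,\e)$ we have $K*\mu\geq-C$ and $V_\e\geq-8\log\e-C$. Hence
$m\geq c\gamma\e^{-4}$.

Let $\mu_\infty$ be a weak limit of $\mu$. Apply Lemma \ref{quant} at an atom
$z\neq p$ of $\mu_\infty$, pass to the limit, and then let $r\to0$. We find
that the atom has mass one. Call these atoms $a_1,\dots,a_n$.

Any other point $x\neq p$ is the centre of a closed ball $B(x,3r)$ which avoids
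$p$ and eventually has $\mu$-measure $\tau\leq\frac18$. On $B(x,2r)$, Jensen's
inequality gives
$$
\rho^2\leq\frac{C\gamma^2}\tau\int_{B(x,3r)}d(\cdot,y)^{-16\tau}d\mu(y).
$$
So $\rho$ is bounded in $L^2(B(x,2r))$. Then $K*\mu$ is bounded on $B(x,r)$,
and $\rho\leq C\gamma$ there. Since $\gamma\to0$, the measure $\mu_\infty$ has
the stated form.

Finally, take $X$ in (\ref{kw}) supported near $a_i$, with $\nabla X(a_i)=0$
and $X(a_i)$ arbitrary. Then $D_X$ is bounded and tends to zero at $(a_i,a_i)$.
Also $V_\e\to V_0+K(\cdot,p)$ smoothly away from $p$. In the limit we get
$X(W_i+V_0)(a_i)=0$.
\eop

Choose $r_0<\frac14$ so small that the closed balls $B_0=B(p,r_0)$ and
$B_i=B(a_i,r_0)$ are disjoint and lie in $U$, and that
$\nabla^2(W_i+V_0)>\frac94g$ on $B_i$ for $i\geq1$. One more smallness
condition on $r_0$ will appear in Lemma \ref{pole}. Let $\nu_i$ be the
restriction of $\mu$ to $B_i$, and $\sigma_i$ its mass. On $B_i$ write
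\begin{equation}\label{local}
\log\rho=\log\gamma-8\int\log d(\cdot,y)\,d\nu_i(y)+\Psi_i .
\end{equation}
Near $\partial B_i$ we have $\rho\leq C\gamma$. Lemmas \ref{reg} and
\ref{limit} therefore show that $\Psi_i\to W_i+V_0$ in $C^2(B_i)$ for
$i\geq1$. Likewise
$$
\Psi_0=\Phi_\e+\omega+\Psi,\qquad
\Phi_\e=-8\int\log d(\cdot,y)\,b_\e(y)\,dy,
$$
where $\Psi$ converges in $C^2(B_0)$ to
$(m-n+1)H(\cdot,p)+\sum K(\cdot,a_i)+V_0$. This limit does not depend on $r_0$.

If $z$ is close to the centre of $B_i$, then $Y$ points outward on
$\partial B_i$. The divergence theorem for $\rho Y$ gives
\begin{equation}\label{poh}
0\leq\int\dv Y\,d\nu_i-4\iint D_Y\,d\nu_i\,d\nu_i+\int Y\Psi_i\,d\nu_i
\leq C\gamma .
\end{equation}
We use this first at the bubbles and then at $p$.

\begin{lemma}\label{bubble}
For $i\geq1$ we eventually have $0<\sigma_i-1\leq C\gamma^{1/2}$.
\end{lemma}

Proof:
Write $\nu=\nu_i$ and $\sigma=\sigma_i$, so that $\sigma\to1$. Let $z$ minimize
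$\int d(x,z)^2d\nu(x)$, and call the minimum $\ell^2$. Then $z\to a_i$,
$\ell\to0$ and $\int\exp_z^{-1}x\,d\nu=0$. Expand $Y\Psi_i$ along the geodesics
from $z$. The linear term has integral zero, so
$$
\tfrac94\ell^2\leq\int Y\Psi_i\,d\nu\leq C\ell^2 .
$$
Together with (\ref{comp}) and (\ref{poh}) this gives
$$
\big(\tfrac94-2\sigma\big)\ell^2-C\gamma\leq4\sigma(\sigma-1)\leq C\ell^2 .
$$
By (\ref{local}), $\liminf\rho/\gamma\geq c\,d(\cdot,a_i)^{-8}$ on $B_i$. Since
$d(\cdot,a_i)^{-6}$ is not integrable, Fatou's lemma gives
$\ell^2/\gamma\to\infty$. Hence
\begin{equation}\label{ex}
0<\sigma-1\leq C\ell^2 .
\end{equation}

It remains to show that $\ell^4\leq C\gamma$. Suppose instead that
$\gamma/\ell^4\to0$. Consider a ball with $\tau=\nu(B(x,2r))\leq\frac18$. On
$B(x,r)\cap B_i$, (\ref{local}) and Jensen's inequality give
$$
\rho\leq C\gamma\,r^{-8(\sigma-\tau)}\frac1\tau\int_{B(x,2r)}
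d(\cdot,y)^{-8\tau}d\nu(y).
$$
Thus $\nu(B(x,r))\leq C\gamma r^{4-8\sigma}$. If $r/\ell$ is bounded below,
then by (\ref{ex}) this becomes
\begin{equation}\label{small}
\nu(B(x,r))\leq C\gamma r^{-4}.
\end{equation}

By Chebyshev's inequality $\nu\{|x|\geq3\ell\}\leq\frac19$. For $t\geq6\ell$ we
cover the annulus $t\leq|x|\leq2t$ by a bounded number of balls of radius $t/4$
centred in it. By (\ref{small}) it has measure at most $C\gamma t^{-4}$.
Summing over dyadic $t$ gives
$$
\int_{|x|\geq6\ell}|x|^2d\nu\leq C\gamma\ell^{-2}=o(\ell^2).
$$
The images of $\nu$ under $x\mapsto\ell^{-1}\exp_z^{-1}x$ therefore converge to
a probability measure $\bar\nu$ on $\R^4$ with mean zero and second moment one.
By (\ref{small}), a point which is not an atom of $\bar\nu$ lies outside its
support. So $\bar\nu$ has an atom $\xi$. Apply Lemma \ref{quant} with centre
$\exp_z\ell\xi$ and radius $r\ell$, pass to the limit, and let $r\to0$. The
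atom has mass one, so $\bar\nu=\delta_\xi$. This is incompatible with the two
moments.
\eop

\begin{lemma}\label{pole}
If $r_0$ is small enough, there is a centre $z$ with $d(z,p)=o(\e)$ such that
$$
I:=\int\min\Big(1,\frac{|x|^2}{\e^2}\Big)d\nu_0\leq C\sigma_0(1-\sigma_0).
$$
\end{lemma}

Proof:
In the coordinates $x=\exp_p\e\xi$, the functions $\Phi_\e+8\log\e$ converge to
$$
\Phi(\xi)=-8\int_{\R^4}\log|\xi-\xi'|\,b(\xi')\,d\xi',
$$
locally in $C^1$ on $\R^4$ and in $C^2$ on $|\xi|\leq\frac12$. The function
$\Phi$ is radial and strictly superharmonic. So $\nabla^2\Phi(0)<0$, and
$\xi\cdot\nabla\Phi<0$ for $\xi\neq0$.

On $B(p,\e/2)$ the function $\omega+\Psi$ is bounded in $C^2$. Hence $\Psi_0$
has a critical point $z$ with $d(z,p)=o(\e)$, and
$$
Y\Psi_0\leq-c_1|x|^2/\e^2\quad\mbox{for }|x|\leq t\e .
$$
Here $t\in(0,\frac18)$ and $c_1>0$ depend only on $b$. After decreasing $c_1$
we also have
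$$
Y\Phi_\e\leq-c_1\quad\mbox{for }x\in B_0,\ |x|\geq t\e .
$$
For $|x|\leq10\e$ this follows from the convergence to $\Phi$. For
$|x|\geq10\e$ and $y\in\supp b_\e$, the convexity of $d(\cdot,y)$ gives
$Y_xd(x,y)\geq d(x,y)-d(z,y)\geq\frac12d(x,y)$, so that $Y\Phi_\e\leq-4$.

For small $r_0$ we have $|Y\Psi|\leq c_1/4$ on $B_0$. To handle $\omega$, let
$\chi$ be a cutoff function supported in $\e/4<d(\cdot,p)<4\e$, equal to $1$ on
$\e/2\leq d(\cdot,p)\leq3\e$, with $|\nabla\chi|\leq C/\e$. Then
$\|\chi Y\|_{C^1}\leq C$, and (\ref{err}) gives
$$
|(1-\chi)Y\omega|\leq\theta\ \mbox{ on }B_0,\qquad
\Big|\int\chi Y\omega\,d\mu\Big|\leq C\theta\mu(\supp\chi)\leq C\theta I.
$$
Altogether $\int Y\Psi_0\,d\nu_0\leq-\frac12c_1I$. Moreover
$\int|x|^2d\nu_0\leq4r_0^2I$. Now (\ref{comp}) and (\ref{poh}) yield
$$
0\leq4\sigma_0+8r_0^2I-4\sigma_0^2-\tfrac12c_1I .
$$
The lemma follows if $8r_0^2\leq c_1/4$.
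\eop

{\it Proof of Proposition \ref{none}}:
If $n=m$, Lemma \ref{bubble} gives $\sum_{i\geq1}\sigma_i>m$, which is
impossible. So $\sigma_0\to m-n\geq1$. By Lemma \ref{pole}, $\sigma_0<1$. Hence
$n=m-1$. The mass outside the balls is $O(\gamma)$, and therefore
\begin{equation}\label{upper}
cI\leq1-\sigma_0=\sum_{i\geq1}(\sigma_i-1)+O(\gamma)\leq C\gamma^{1/2}.
\end{equation}

We now bound $I$ from below. Let $z$ be as in Lemma \ref{pole} and put
$\ell=\e\sqrt I$. By (\ref{upper}) and Lemma \ref{limit} we have $I\leq C\e^2$,
so $cI\leq\ell\leq\e$. For $|x|\leq\ell$,
\begin{align*}
\int\log d(x,y)\,d\nu_0(y)
&\leq\sigma_0\log\ell+\int\log\Big(1+\frac{|y|}\ell\Big)d\nu_0(y)\\
&\leq\sigma_0\log\ell+1+I\log\Big(1+\frac1\ell\Big)
\leq\sigma_0\log\ell+C .
\end{align*}
Here we used the Cauchy-Schwarz inequality on $|y|\leq\e$, and the fact that
$|y|>\e$ has $\nu_0$-measure at most $I$. Also $\Psi_0\geq-8\log\e-C$ on
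$B(z,\ell)$. Integrating $\rho$ over this ball, we get from (\ref{local})
$$
1>\sigma_0\geq c\gamma\e^{-8}\ell^{4-8\sigma_0}.
$$
In particular $\ell\geq\gamma^{1/(8\sigma_0-4)}$. By (\ref{upper}) the exponent
is $\frac14+O(\gamma^{1/2})$, so eventually $\ell\geq\frac12\gamma^{1/4}$. Thus
$I\geq\gamma^{1/2}/4\e^2$, which contradicts (\ref{upper}) as $\e\to0$.
\eop

\section{The nonexistence theorem}

In this section we approximate the limit equation by the equations (\ref{main})
of actual metrics, and prove Theorem \ref{t1}. In the three lemmas, $(M,g)$ is
any compact four-manifold.

Call a sequence of smooth metrics $g_k$ {\it admissible} if it is bounded in
$C^2$, converges to $g$ in $C^1$, and each $g_k$ has the volume form of $g$.
Quantities belonging to $g_k$ carry the index $k$.

\begin{lemma}\label{osc}
Let $\varphi\in C^\infty(M)$. There are metrics $g_{k,\tau}$, smooth in
$\tau\in[0,2]$ and equal to $g$ outside $\supp\varphi$, with the following
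property. Whenever $\tau_k\to\tau$, the sequence $g_k=g_{k,\tau_k}$ is
admissible, $R_k\to R$ uniformly, and
$$
|\Ric_k|^2\to|\Ric|^2+4\tau^2\varphi^2\quad\mbox{weakly$^*$ in }L^\infty .
$$
In particular $Q_k\to Q-\tau^2\varphi^2$ as distributions.
\end{lemma}

Proof:
Take smooth functions $\chi_\alpha$, supported in finitely many coordinate
balls, with $\sum\chi_\alpha^2=1$. Let $\xi_\alpha$ be a constant multiple of a
coordinate function on the corresponding ball. Choose the multiples so that
$|d\xi_\alpha|\neq|d\xi_\beta|$ on $\supp\chi_\alpha\cap\supp\chi_\beta$ for
$\alpha\neq\beta$. On each ball choose a field $A_\alpha$ of symmetric trace
free endomorphisms with $A_\alpha\nabla\xi_\alpha=0$ and
$|A_\alpha|^2|d\xi_\alpha|^4=32$. Put
$$
h=\frac{\tau\varphi}{k^2}\sum_\alpha\chi_\alpha A_\alpha\cos k\xi_\alpha,
\qquad g_{k,\tau}=g(e^h\,\cdot,\cdot).
$$
These metrics are admissible. The principal part of the linearized Ricci tensor
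is
$$
\tfrac12(\nabla^l\nabla_ih_{jl}+\nabla^l\nabla_jh_{il}-\Delta h_{ij}
-\nabla_i\nabla_j{\rm tr}\,h).
$$
By the choice of $A_\alpha$, only the third term contributes at order one. So
$$
\Ric_k=\Ric+\frac{\tau_k\varphi}2\sum_\alpha\chi_\alpha|d\xi_\alpha|^2
A_\alpha\cos k\xi_\alpha+O(1/k),\qquad R_k=R+O(1/k).
$$
The functions $\cos k\xi_\alpha$, and the products
$\cos k\xi_\alpha\cos k\xi_\beta$ with $\alpha\neq\beta$, tend weakly to zero,
while $\cos^2k\xi_\alpha$ tends weakly to $\frac12$. The lemma follows.
\eop

If $g$ depends smoothly on a further parameter in a short interval, the
$A_\alpha$ can be chosen to do so too. The convergence is then uniform in that
parameter.

\begin{lemma}\label{est}
Let $g_k$ be admissible.

$(i)$ The quadratic form of $P_k-P$ on $L^2_2$ tends to zero in norm.

$(ii)$ Let $P_ku_k=\Delta_kA_k+\dv Z_k+F_k$. If $u_k$, $A_k$, $Z_k$, $F_k$ are
bounded in $L^2_2$, $L^\infty$, $L^3$, $L^{3/2}$ respectively, then $u_k$ is
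bounded in $L^6_2\subset C^{1,1/3}$.

$(iii)$ If $u_k\to u$ weakly in $L^{3/2}_2$, then $P_ku_k\to Pu$ as
distributions.
\end{lemma}

Proof:
We have $\int vP_ku=\int\Delta_ku\,\Delta_kv+T_k(du,dv)$. The coefficients of
$\Delta_k$ converge uniformly to those of $\Delta$, and $T_k\to T$ weakly$^*$
in $L^\infty$. Together with Rellich's theorem, this gives $(i)$ and $(iii)$.

For $(ii)$, write
$$
\Delta_k(\Delta_ku_k-A_k)=\dv(Z_k+T_k\nabla u_k)+F_k .
$$
The $L^s$ estimates for $\Delta_k$ are uniform in $k$. The gradients
$\nabla u_k$ are bounded in $L^4$, and $L^{6/5}_2$ embeds in
$L^{3/2}_1\cap L^3$. So the right side is bounded in the dual of $L^{6/5}_2$.
By duality $\Delta_ku_k-A_k$ is bounded in $L^6$, and then $u_k$ is bounded in
$L^6_2$.
\eop

\begin{lemma}\label{green}
Let $g_k$ be admissible, and suppose that $P\geq0$ and $\ker P=\R$. Then the
same holds for $P_k$ when $k$ is large. Moreover $E_k=K_k-K$ satisfies
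$$
|E_k|\leq\theta_k,\qquad|(X_x+X_y)E_k|\leq\theta_k\|X\|_{C^1}
$$
off the diagonal, for all vector fields $X$, where $\theta_k\to0$.
\end{lemma}

Proof:
By Lemma \ref{est}$(i)$, for large $k$ we have
\begin{equation}\label{coer}
\int_MuP_ku\geq c\|u\|^2_{L^2_2}\quad\mbox{whenever}\quad\int_Mu=0 .
\end{equation}

The curvatures of the $g_k$ are bounded, and by Cheeger's lemma their
injectivity radii are bounded below. Let $\zeta(r)$ be a cutoff function equal
to $1$ near $0$, with sufficiently small support independent of $k$. Put
$L_k=\zeta(d_k)\log d_k$ and $G_k=K_k+8L_k$, and define $L$, $G$ in the same
way for $g$. For $r=d_k(\cdot,y)$, comparison gives $\Delta_kr=3/r+O(r)$.
Hence, uniformly in $k$ and $y$,
$$
\Delta_kL_k=2\zeta r^{-2}+O(1),\qquad
\Delta_k(2\zeta r^{-2})=-8\pi^2\delta_y+O(r^{-2}).
$$
It follows that
$$
P_kG_k(\cdot,y)=\Delta_kO(1)+\dv O(r^{-1})+O(r^{-2}).
$$
The mean of $G_k(\cdot,y)$ is bounded. By (\ref{coer}) this function is bounded
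in $L^2_2$, and by Lemma \ref{est}$(ii)$ in $L^6_2$. Consequently
$K_k(\cdot,y)$ is bounded in $L^{3/2}_2$.

Let $y_k\to y$. By Lemma \ref{est}$(iii)$, the only possible weak limit of
$K_k(\cdot,y_k)$ is $K(\cdot,y)$. Since $d_k/d\to1$ uniformly, $L_k-L\to0$
uniformly. Therefore $G_k(\cdot,y_k)\to G(\cdot,y)$ in $C^1$. By symmetry,
$G_k\to G$ in $C^1(M\times M)$.

It remains to consider $(X_x+X_y)(L_k-L)$. Since
$r(\zeta(r)\log r)'$ is bounded and continuous, it suffices to treat
$(X_x+X_y)\log d_k$ for $x$ and $y$ in a small coordinate ball. Let $e_k$ be
the unit tangent of the $g_k$-segment from $x$ to $y$. The first variation
formula and the geodesic equation give, in coordinates,
$$
(X_x+X_y)\log d_k=g_k(y)\Big(\frac{X(y)-X(x)}{d_k},e_k\Big)
+\frac{X^i(x)}{2d_k}\int_0^{d_k}(\partial_ig_k)(e_k,e_k)\,dt .
$$
The segments and their unit tangents converge to those of $g$, uniformly in
$x\neq y$. For $d(x,y)$ bounded below this follows by compactness, and in
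general the direction of $e_k$ is within $O(d(x,y))$ of that of $y-x$. As
$g_k\to g$ in $C^1$, the right side differs from its value for $g$ by
$o(1)\|X\|_{C^1}$.
\eop

{\it Proof of Theorem \ref{t1}}:
Let $(M,g)$ and $f$ be as in Section 3, and fix $\e$ and $\theta$ for which
Proposition \ref{none} holds. The supports of $f$ and $b_\e$ are disjoint, so
there is a smooth $\varphi$ with $\varphi^2=8\pi^2(f+b_\e)$. The total
$Q$-curvature of the metrics $g_{k,\tau}$ of Lemma \ref{osc} converges
uniformly in $\tau$ to $\int(Q-\tau^2\varphi^2)$. This limit is strictly
decreasing in $\tau$ and equals $8\pi^2m$ at $\tau=1$. So there are
$\tau_k\to1$ such that $g_k=g_{k,\tau_k}$ has total $Q$-curvature exactly
$8\pi^2m$. By Lemma \ref{green}, $P_k\geq0$ and $\ker P_k=\R$ for large $k$.

Put $v_k=-K_k*Q_k/8\pi^2$. This function has mean zero and satisfies
$$
P_kv_k=-8Q_k+\frac{64\pi^2m}{|M|}=\Delta_k\big(\tfrac23R_k\big)+O(1).
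$$
By (\ref{coer}) and Lemma \ref{est}$(ii)$ it is bounded in $L^6_2$. By Lemmas
\ref{osc} and \ref{est}$(iii)$ it converges in $C^1$ to
$-K*(Q-\varphi^2)/8\pi^2=V_\e$.

Suppose that $u$ solves (\ref{main}) for $g_k$. Then $\rho=me^{4u}$ is a
constant multiple of $\exp(K_k*\mu+v_k)$. Thus (\ref{approx}) holds with
$$
\omega=E_k*\mu+v_k-V_\e .
$$
The following estimates, for $k\to\infty$, do not depend on $u$. By Lemma
\ref{green}, $\|\omega\|_{C^0}=o(1)$. Outside $\supp\varphi$ we have $g_k=g$,
and hence $P\omega=0$. The compact set $U_\e$ does not meet $\supp\varphi$, so
interior estimates give $\|\omega\|_{C^2(U_\e)}=o(1)$. Finally,
$$
\int X\omega\,d\mu=\frac12\iint(X_x+X_y)E_k\,d\mu\,d\mu
+\int X(v_k-V_\e)\,d\mu .
$$
The first integrand vanishes unless $x$ or $y$ lies in $\supp X$. The right
side is therefore $o(1)\|X\|_{C^1}\mu(\supp X)$.

For large $k$, then, $\rho$ is an $(\e,\theta)$-solution, and there is none. So
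$g_k$ has all the required properties.
\eop

\section{The Paneitz operator on a product of surfaces}

In this section we prove Theorem \ref{t2}. If (\ref{main}) has a solution and
$P\psi=0$, then $\int Q\psi=\kappa\int\psi e^{4u}$. It is therefore enough to
find a metric and a function $\psi$ with
\begin{equation}\label{gover}
P\psi=0,\qquad\Big|\int_MQ\psi\Big|>|\kappa|\max|\psi| .
\end{equation}
This property passes to a covering of degree $N$, which multiplies $\kappa$ by
$N$. Our manifold will have connected coverings of every degree. We may thus
assume that $|\kappa|$ is as small as we please.

Let $(\Sigma_1,g_1)$ be a hyperbolic surface of genus two with first eigenvalue
$\lambda_1<\frac14$, for instance one with a short separating geodesic. On
every hyperbolic surface of genus two the second positive eigenvalue exceeds
$\frac14$ ([OR]). So $\lambda_1$ is simple. Let $\psi$ be an eigenfunction for
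it. Let $(\Sigma_2,g_2)$ be the Bolza surface, whose first eigenvalue exceeds
$3$ ([J]).

On $M=\Sigma_1\times\Sigma_2$ consider $g^s=g_1+s^{-1}g_2$. It has constant
$Q=\frac16(4s-1-s^2)$. On a product of eigenfunctions of the factors, with
eigenvalues $\lambda$ for $g_1$ and $\lambda'$ for $s^{-1}g_2$, the operator
$P$ acts by the number
$$
\lambda\big(\lambda-\tfrac23(2s-1)\big)
+\lambda'\big(\lambda'+2\lambda-\tfrac23(2-s)\big).
$$
Define $s_0\in(\frac12,\frac{11}{16})$ by $\frac23(2s_0-1)=\lambda_1$. For $s$
near $s_0$ the second term is positive unless $\lambda'=0$. So for $g^{s_0}$ we
have $P\geq0$, the kernel is spanned by $1$ and $\psi$, and the total
$Q$-curvature $\kappa_0$ is positive. Let $\Lambda$ denote the lowest
eigenvalue of $P$ on functions of mean zero. Near $s_0$ it equals
$-\frac43\lambda_1(s-s_0)$. From now on we multiply $g^s$ by $(s/s_0)^{1/2}$,
which makes the volume form independent of $s$.

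\medskip
{\it Proof of Theorem \ref{t2}}:
Choose a smooth $\varphi_0$ with $\int\varphi_0^2=1$ and
$\int\varphi_0^2\psi\neq0$. Put $\varphi=(\kappa_0-\kappa)^{1/2}\varphi_0$. For
small $|\kappa|$ we have
\begin{equation}\label{strict}
\Big|\int_M\varphi^2\psi\Big|>|\kappa|\max|\psi| .
\end{equation}
Let $g^s_{k,\tau}$ be the metrics of Lemma \ref{osc} for $g^s$ and $\varphi$.
By Lemmas \ref{osc} and \ref{est}$(i)$, the continuous maps
$$
(s,\tau)\mapsto\Big(\Lambda(g^s_{k,\tau}),\ \int_MQ(g^s_{k,\tau})-\kappa\Big)
$$
converge uniformly near $(s_0,1)$ to
$$
(s,\tau)\mapsto\Big(\Lambda(g^s),\ \int_MQ(g^s)-\kappa
-\tau^2(\kappa_0-\kappa)\Big).
$$
The limit has a nondegenerate zero at $(s_0,1)$. By degree theory the
approximating maps have zeros $(s_k,\tau_k)\to(s_0,1)$.

The corresponding metrics $g_k$ form an admissible sequence for $g^{s_0}$. They
have total $Q$-curvature $\kappa$, and there are functions $\psi_k$ of mean
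zero with $P_k\psi_k=0$ and $\|\psi_k\|=\|\psi\|$. By Lemma \ref{est}, after
passing to a subsequence and changing signs, $\psi_k\to\psi$ uniformly and
weakly in $L^6_2$. Lemma \ref{osc} now gives
\begin{align*}
\int_MQ_k\psi_k
&=\frac1{12}\int_M\big(-R_k\Delta_k\psi_k+(R_k^2-3|\Ric_k|^2)\psi_k\big)\\
&\to\int_M(Q-\varphi^2)\psi=-\int_M\varphi^2\psi .
\end{align*}
By (\ref{strict}), the pair $g_k$, $\psi_k$ satisfies (\ref{gover}) for large
$k$.
\eop

\vspace{.2in}

\begin{center}
{\large\bf REFERENCES}
\end{center}
\footnotesize
\begin{description}

\item[{[AN]}] Ahmedou, M. and Ndiaye, C. B., Morse theory and the resonant
$Q$-curvature problem, arXiv:1409.7919.

\item[{[BC]}] Bergeron, N. and Clozel, L., Quelques cons\'equences des travaux
d'Arthur pour la topologie des vari\'et\'es hyperboliques, Invent. Math.
192(2013), 505-532.

\item[{[BM]}] Brezis, H. and Merle, F., Uniform estimates and blow-up behavior
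for solutions of $-\Delta u=V(x)e^u$ in two dimensions, Comm. Partial Diff.
Equat. 16(1991), 1223-1253.

\item[{[B]}] Burnett, G. A., The high-frequency limit in general relativity,
J. Math. Phys. 30(1989), 90-96.

\item[{[CY]}] Chang, S.-Y. A. and Yang, P. C., Extremal metrics of zeta
function determinants on 4-manifolds, Ann. Math. 142(1995), 171-212.

\item[{[CL]}] Chen, C.-C. and Lin, C.-S., Sharp estimates for solutions of
multi-bubbles in compact Riemann surfaces, Comm. Pure Appl. Math. 55(2002),
728-771.

\item[{[DJLW]}] Ding, W., Jost, J., Li, J. and Wang, G., The differential
equation $\Delta u=8\pi-8\pi he^u$ on a compact Riemann surface, Asian J. Math.
1(1997), 230-248.

\item[{[DM]}] Djadli, Z. and Malchiodi, A., Existence of conformal metrics with
constant $Q$-curvature, Ann. Math. 168(2008), 813-858.

\item[{[DR]}] Druet, O. and Robert, F., Bubbling phenomena for fourth-order
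four-dimensional PDEs with exponential growth, Proc. Amer. Math. Soc.
134(2006), 897-908.

\item[{[ES]}] Eastwood, M. G. and Singer, M. A., The Fr\"ohlicher spectral
sequence on a twistor space, J. Diff. Geom. 38(1993), 653-669.

\item[{[G]}] Gover, A. R., $Q$ curvature prescription; forbidden functions and
the GJMS null space, Proc. Amer. Math. Soc. 138(2010), 1453-1459.

\item[{[J]}] Jenni, F., \"Uber den ersten Eigenwert des Laplace-Operators auf
ausgew\"ahlten Beispielen kompakter Riemannscher Fl\"achen, Comment. Math.
Helv. 59(1984), 193-203.

\item[{[KW]}] Kazdan, J. and Warner, F., Curvature functions for compact
2-manifolds, Ann. Math. 99(1974), 14-47.

\item[{[LLL]}] Li, J., Li, Y. and Liu, P., The $Q$-curvature on a 4-dimensional
Riemannian manifold $(M,g)$ with $\int_MQ\,dV_g=8\pi^2$, Adv. Math. 231(2012),
2194-2223.

\item[{[M]}] Malchiodi, A., Compactness of solutions to some geometric
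fourth-order equations, J. Reine Angew. Math. 594(2006), 137-174.

\item[{[N1]}] Ndiaye, C. B., Algebraic topological methods for the
supercritical $Q$-curvature problem, Adv. Math. 277(2015), 56-99.

\item[{[N2]}] Ndiaye, C. B., Sharp estimates for bubbling solutions to some
fourth-order geometric equations, Int. Math. Res. Not. (2017), 643-676.

\item[{[OR]}] Otal, J.-P. and Rosas, E., Pour toute surface hyperbolique de
genre $g$, $\lambda_{2g-2}>1/4$, Duke Math. J. 150(2009), 101-115.

\end{description}
\end{document}
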